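\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}

\title{Pillars in the cube and the gap of the Lov\'asz theta function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lov\'asz theta function, vector coloring, pillar methods, nearly orthogonal sets}
\subjclass[2020]{05C69, 52C35, 90C22}

\begin{document}
\begin{abstract}
We prove that there are graphs on $N$ vertices whose Lov\'asz number exceeds their independence number by a factor of order $N/\log^3N$.
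This improves Feige's factor $N/2^{O(\sqrt{\log N})}$ and is optimal up to one logarithm.
We also find strictly vector $\kappa$-colorable graphs with independence number $N^{O(1/\kappa)}$, which is optimal up to the implied constant.
The proofs combine a pillar decomposition with a local estimate for inner products between two large subsets of the cube.
The same method raises the exponent in the Alon--Szegedy lower bound for nearly orthogonal sets from order $\log k/\log\log k$ to order $\sqrt k/\log k$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

An assignment of unit vectors to the vertices of a graph is called a \emph{strict vector $\kappa$-coloring} if the two ends of every edge have inner product exactly $-1/(\kappa-1)$.
For example, an ordinary $\kappa$-coloring becomes one when the colors are replaced by the vertices of a regular simplex.
An equiangular set with inner products $\pm1/m$ is a strict vector $(m+1)$-coloring of its Seidel graph, whose edges are the pairs with negative inner product.
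The least possible $\kappa$ for a graph $G$ is the Lov\'asz number $\vartheta(\overline G)$ of its complement~\cite{KMS}.
Lov\'asz~\cite{Lov} introduced $\vartheta$ to bound the Shannon capacity, and it has become the standard semidefinite bound for the independence number $\alpha(G)$ and the chromatic number $\chi(G)$:
\[
\alpha(G)\le\vartheta(G),\qquad \vartheta(\overline G)\le\chi(G).
\]

How far from the truth can these bounds be on $N$ vertices?
It was once conjectured that $\vartheta(G)=O(\sqrt N)\,\alpha(G)$.
Feige~\cite{Fei} disproved this with randomized graph products, which give $\vartheta(G)/\alpha(G)\ge N/2^{O(\sqrt{\log N})}$.
In the other direction, a theorem of Erd\H os~\cite{Erd} shows that the ratio is always $O(N/\log^2N)$.
Feige, Langberg and Schechtman~\cite{FLS} studied the weaker \emph{vector chromatic number} $\chi_v$, for which adjacent vertices need only have inner product \emph{at most} $-1/(\kappa-1)$.
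They found graphs with $\chi_v=O(\log N/\log\log N)$ and polylogarithmic independence number.
Their graphs are sampled from a sphere and their edges use a whole interval of inner products, so the corresponding question for $\vartheta$ remained open.

\begin{prob}[cf.~\cite{Fei,FLS}]
\label{prob:main}
Can $\vartheta(G)/\alpha(G)$ and $\chi(G)/\vartheta(\overline G)$ be as large as $N/(\log N)^{O(1)}$ for graphs on $N$ vertices?
\end{prob}

The main result of this paper is that they can.
Throughout, logarithms are natural, and $c,C$ denote positive absolute constants whose values may change from one statement to the next.

\begin{thm}
\label{thm:main}
For every $N\ge3$ there is a graph $G$ on $N$ vertices with
\[
\alpha(G)\le C\log^2N,\qquad \vartheta(\overline G)\le C\log N,\qquad \vartheta(G)\ge\frac{N}{C\log N}.
\]
In particular, $\vartheta(G)/\alpha(G)$ and $\chi(G)/\vartheta(\overline G)$ are both at least $cN/\log^3N$.
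\end{thm}

The case of a bounded number of colors is of separate interest.
If $\vartheta(\overline G)\le\kappa$, then $G$ has no clique with more than $\kappa$ vertices, and the Erd\H os--Szekeres bound on Ramsey numbers gives $\alpha(G)>N^{1/\kappa}-1$.
For fixed $\kappa$, semidefinite rounding improves the exponent to $3/(\kappa+1)-o(1)$; see~\cite{KMS,AK}.
Our second result shows that only the constant in this exponent can ever be improved.

\begin{thm}
\label{thm:kappa}
Let $N\ge16$ and $2\le\kappa\le\log N/\log\log N$.
There is a graph $G$ on $N$ vertices with $\vartheta(\overline G)\le\kappa$, $\vartheta(G)\ge N/\kappa$ and $\alpha(G)\le N^{C/\kappa}$.
\end{thm}

A geometric problem of Erd\H os is closely related.
Let $M(d,k)$ be the maximum number of nonzero vectors in $\R^d$ such that any $k+1$ of them include an orthogonal pair.
Rosenfeld~\cite{Ros} proved that $M(d,2)=2d$.
Alon and Szegedy~\cite{AS} showed that $M(d,k)\ge d^{c\log k/\log\log k}$ for $k\ge3$ and large $d$, refuting a conjecture of F\"uredi and Stanley~\cite{FS}.
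Much larger sets have been found over finite fields~\cite{CH,HMMW}.
Over the reals we obtain the exponent $c\sqrt k/\log k$ (Theorem~\ref{thm:orth}).
Table~\ref{tb:bounds} compares our results with the best earlier bounds known to us.

\begin{table}[h]
\centering\small
\caption{Maximum values of four quantities, up to constant factors}
\label{tb:bounds}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{c|ccc}
 & earlier lower bound & this paper & upper bound\\ \hline
$\vartheta(G)/\alpha(G)$ & $N/2^{O(\sqrt{\log N})}$ \cite{Fei} & $N/\log^3N$ & $N/\log^2N$ \cite{Erd}\\
$\chi(G)/\chi_v(G)$ & $N/(\log N)^{O(1)}$ \cite{FLS} & $N/\log^2N$ & $N/\log^2N$ \cite{Erd}\\
$\vartheta(G)$ when $\alpha(G)\le k$ & $N^{1-O(1/\log k)}$ \cite{Fei} & $N^{1-O(\log k/\sqrt k)}$ & $N^{1-2/(k+1)}$ \cite{AK}\\
$M(d,k)$, $k$ fixed & $d^{c\log k/\log\log k}$ \cite{AS} & $d^{c\sqrt k/\log k}$ & $d^{(k+1)/3}$ \cite{Bal}
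\end{tabular}
\end{table}

Our argument resembles the pillar method of Lemmens and Seidel~\cite{LS}, as used by Lin and Yu~\cite{LY} for equiangular lines.
One fixes a small base inside a configuration, sorts the other vectors into pillars by their inner products with the base, and controls the pillars through an estimate involving two classes of vectors at a time.
We study the independent sets of a graph on $\pm1$ vectors whose edges have one prescribed inner product.
In~\cite{LY} the estimate for two classes comes from a Schur complement.
Here it has to reach classes of exponentially small density, and we prove it by entropy methods (Theorem~\ref{thm:two}).
This is the new ingredient.
The way we then count independent sets is due to Kleitman and Winston~\cite{KW} and to Alon and R\"odl~\cite{AR}, and passing to a small random sample follows~\cite{Fei,FLS}.

The paper is arranged as follows.
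Section~\ref{sec:prereq} fixes notation and states the results that we quote.
Section~\ref{sec:two} studies inner products between two large subsets of the cube.
In Section~\ref{sec:gap} we prove Theorems~\ref{thm:main} and~\ref{thm:kappa}, and determine the gap of $\chi_v$ up to a constant factor.
Section~\ref{sec:orth} treats nearly orthogonal sets.
We end with two problems that are left open.

\section{Prerequisites}
\label{sec:prereq}

\begin{defn}[\cite{Lov,KMS}]
The \emph{Lov\'asz number} $\vartheta(G)$ is the maximum of $\sum_{i,j}B_{ij}$ over all positive semidefinite matrices $B$ of trace $1$ with $B_{ij}=0$ on the edges of $G$.
The \emph{vector chromatic number} $\chi_v(G)$ is the infimum of all $\kappa>1$ for which there are unit vectors $v_i$ with $\ip{v_i}{v_j}\le-1/(\kappa-1)$ on the edges of $G$.
\end{defn}

Requiring equality on the edges in the second definition gives $\vartheta(\overline G)$.
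With $\omega$ denoting the clique number, we have $\omega(G)\le\chi_v(G)\le\vartheta(\overline G)\le\chi(G)$; see~\cite{Lov,KMS}.
Erd\H os~\cite{Erd} proved that
\begin{equation}
\label{eq:erdos}
\chi(G)/\omega(G)\le CN/\log^2N
\end{equation}
for every graph on $N\ge3$ vertices.
This gives the first two upper bounds in Table~\ref{tb:bounds}.

\begin{prop}[\cite{Lov}]
\label{prop:gram}
If a graph $G$ on $N$ vertices has a strict vector $\kappa$-coloring, then $\vartheta(G)\ge N/\kappa$.
\end{prop}

\begin{proof}
Take $B=((\kappa-1)V+J)/(\kappa N)$, where $V$ is the Gram matrix of the coloring and $J$ is the all-one matrix.
\end{proof}

From now on $r$ is a positive multiple of $4$.
Let $Q=\{\pm1\}^r$, let $\Omega\subset Q$ consist of the vectors with an even number of negative entries, and let $\mu$ be the uniform probability measure on $\Omega$.
All inner products within $\Omega$ are multiples of $4$.

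\begin{defn}[cf.~\cite{LS,LY}]
A \emph{base} is a finite sequence of vectors in $\R^r$.
Two points of $Q$ lie in the same \emph{pillar} over a base if they have the same inner product with each of its members.
\end{defn}

Unlike in~\cite{LS,LY}, a base need not be a clique.
In Section~\ref{sec:two} it will consist of coordinate vectors, so that the pillars are subcubes.
In Section~\ref{sec:gap} it will be drawn from $\Omega$.

All measures below are probability measures.
We write $D(\tilde\nu\|\nu)=\sum_x\tilde\nu(x)\log(\tilde\nu(x)/\nu(x))$ for relative entropy.
It does not increase when the same random map is applied to both measures, and it satisfies the Gibbs variational formula
\begin{equation}
\label{eq:gibbs}
\log\E_\nu e^{F}=\max_{\tilde\nu}\bigl(\E_{\tilde\nu}F-D(\tilde\nu\|\nu)\bigr).
\end{equation}
For a measure $\nu$ on $Q$, let $h(\nu)=\E_\nu x$ be its center, and let $D(\nu)$ be its entropy relative to the uniform measure on $Q$.
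Applying \eqref{eq:gibbs} to the uniform measure and $F=\ip{x}{h(\nu)}$, and using $\cosh a\le e^{a^2/2}$, we get
\begin{equation}
\label{eq:center}
|h(\nu)|^2\le2D(\nu).
\end{equation}
We need two further inequalities.

\begin{thm}[Marton~\cite{Mar}]
\label{thm:marton}
For every measure $\nu$ on $Q$ there is a coupling of $x\sim\nu$ with a uniform point $\bar x\in Q$ whose expected Hamming distance is at most $\sqrt{rD(\nu)/2}$.
Equivalently, $\E|x-\bar x|^2\le\sqrt{8rD(\nu)}$.
\end{thm}

\begin{thm}[Beckner~\cite{Bec}]
\label{thm:beckner}
For $\zeta\in\mathbb C$, let $T_\zeta$ be the linear operator on functions on $Q$ that multiplies $\prod_{j\in I}x_j$ by $\zeta^{|I|}$.
If $1<p\le2$, $1/p+1/p'=1$ and $\zeta=i\sqrt{p-1}$, then $\|T_\zeta f\|_{p'}\le\|f\|_p$, where the norms refer to the uniform measure on $Q$.
\end{thm}

\section{Inner products between two large subsets of the cube}
\label{sec:two}

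This section is devoted to the following estimate.

\begin{thm}
\label{thm:two}
There are positive absolute constants $c_1,C_1,r_1$ with the following property.
Let $r\ge r_1$ and $s$ be multiples of $4$, let $t\ge1$, and let $A,B\subset\Omega$ satisfy $\mu(A),\mu(B)\ge e^{-t}$.
Let $p_s(A,B)$ be the proportion of pairs $(x,y)\in A\times B$ with $\ip xy=s$.
\begin{enumerate}[$(1)$]
\item If $t\le\sqrt r/64$ and $|s|\le2\sqrt r$, then $p_s(A,B)\ge c_1/\sqrt r$.
\item If $t+|s|\le c_1r$, then $p_s(A,B)\ge (c_1/r)\exp\bigl(-C_1(t+|s|)^2/r\bigr)$.
\end{enumerate}
\end{thm}

Frankl and R\"odl~\cite{FR} showed that large subsets of the cube realize prescribed distances, and a density version appears in~\cite{BHM}.
For $s=0$, part~(1) is a discrete analogue of an estimate of Klartag and Regev~\cite{KR} on the sphere.
What matters in part~(2) is that the exponent is quadratic, and hence much smaller than $t$ when $t$ and $|s|$ are comparable and small relative to $r$.

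In a pillar of an equiangular set, each vector is a common center plus a residual part, and the two contributions to an inner product can be handled separately.
We begin by splitting any measure on $Q$ into pieces with a similar property.
Decompositions into well concentrated pieces have been used by Austin~\cite{Aus} and Eldan~\cite{Eld}; the version needed here is elementary.
Put $\lambda=1.01$ and
\[
g(\nu)=D(\nu)-\frac{|h(\nu)|^2}{2\lambda}.
\]
By \eqref{eq:center},
\begin{equation}
\label{eq:gD}
0\le D(\nu)/101\le g(\nu)\le D(\nu).
\end{equation}
For a convex combination $\nu=\sum_ja_j\nu_j$ with positive weights, direct expansion gives
\begin{equation}
\label{eq:mix}
\sum_ja_jg(\nu_j)-g(\nu)=\sum_ja_j\Bigl(D(\nu_j\|\nu)-\frac{|h(\nu_j)-h(\nu)|^2}{2\lambda}\Bigr).
\end{equation}

\begin{defn}
A measure $\nu$ on $Q$ is \emph{stable} if $|h(\tilde\nu)-h(\nu)|^2\le2\lambda D(\tilde\nu\|\nu)$ for every measure $\tilde\nu$.
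\end{defn}

By \eqref{eq:gibbs}, a stable measure satisfies
\begin{equation}
\label{eq:subg}
\E_\nu e^{\ip{x-h(\nu)}{v}}\le e^{\lambda|v|^2/2}\qquad(v\in\R^r).
\end{equation}
Comparing second order terms at $v=0$ shows that its covariance matrix is at most $\lambda I$.

\begin{lem}
\label{lem:decomp}
Every measure $\nu$ on $Q$ is a finite convex combination $\sum_ja_j\nu_j$ of stable measures with $\sum_ja_jg(\nu_j)\le g(\nu)$.
\end{lem}

\begin{proof}
The function $g$ is continuous on a finite-dimensional simplex, so the convex hull of its graph is compact.
Hence some finite decomposition of $\nu$, with all $a_j>0$, minimizes $\sum_ja_jg(\nu_j)$.
The minimum is at most $g(\nu)$.

Suppose that $\nu_j$ is not stable, with witness $\tilde\nu$.
The support of $\tilde\nu$ lies in that of $\nu_j$, so for small $\tau>0$ we can write $\nu_j=\tau\tilde\nu+(1-\tau)\nu^\tau$ with a measure $\nu^\tau$.
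Apply \eqref{eq:mix} to this splitting.
The term of $\tilde\nu$ is a negative multiple of $\tau$, while the term of $\nu^\tau$ is $O(\tau^2)$.
For small $\tau$ this contradicts minimality.
\end{proof}

Fix $s\in4\mathbb Z$.
A \emph{stable pair} consists of two stable measures $\nu,\nu'$ supported on $\Omega$.
For such a pair we write $h=h(\nu)$, $h'=h(\nu')$ and
\[
P(\nu,\nu')=(\nu\times\nu')\{(x,y):\ip xy=s\},\qquad
w=\frac{s-\ip h{h'}}{\sqrt r},\qquad
Z=\frac{\ip xy-\ip h{h'}}{\sqrt r}.
\]
Suppose that $D(\nu),D(\nu')\le\delta r$ with $\delta\le1$, and put $\gamma=(8\delta)^{1/4}$.
The couplings of Theorem~\ref{thm:marton} allow us to write
\begin{equation}
\label{eq:split}
x=h+\bar x+u,\qquad y=h'+\bar y+v,
\end{equation}
where $\bar x,\bar y$ are uniform on $Q$ and $\E u=\E v=0$.
Each of $|h|^2$, $|h'|^2$, $\E|u|^2$ and $\E|v|^2$ is at most $\gamma^2r$.

We first treat the case where the inner product of the centers is close to $s$.

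\begin{lem}
\label{lem:local}
There are absolute constants $\delta,c_0\in(0,1)$ and $r_0$ such that, if $r\ge r_0$, every stable pair with $D(\nu),D(\nu')\le\delta r$ and $|w|\le15$ satisfies $P(\nu,\nu')\ge c_0/\sqrt r$.
\end{lem}

\begin{proof}
Let $(x,\bar x)$ and $(y,\bar y)$ be independent.
From \eqref{eq:split},
\[
\sqrt r\,Z-\ip{\bar x}{\bar y}=\ip h{y-h'}+\ip{x-h}{h'}+\ip u{y-h'}+\ip{\bar x}v.
\]
By independence and the covariance bound, each term on the right has $L^2$ norm at most $\gamma\sqrt{\lambda r}$.
Therefore
\begin{equation}
\label{eq:clt}
\bigl|\E e^{i\tau Z}-\cos^r(\tau/\sqrt r)\bigr|\le5\gamma|\tau|\qquad(\tau\in\R).
\end{equation}

To control large $\tau$, we discard the heavy points.
The negative part of $\log(2^r\nu(x))$ has $\nu$-expectation at most $1$.
By Markov's inequality, the set where $2^r\nu(x)>e^{r/10}$ has $\nu$-measure at most $\eta:=10\delta+10/r$.
Condition $\nu$ on the complement of this set, and do the same for $\nu'$.
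Let $f,f'$ be the densities of the new measures with respect to the uniform measure on $Q$, and let $\psi$ be the characteristic function of the same function $Z$ under their product.
We may assume that $\eta\le1/2$ and $r\ge28$.
Then $f,f'\le2e^{r/10}\le e^{r/8}$, and \eqref{eq:clt} gives
\begin{equation}
\label{eq:clt2}
\bigl|\psi(\tau)-\cos^r(\tau/\sqrt r)\bigr|\le5\gamma|\tau|+4\eta.
\end{equation}

Let $0<\varphi\le\pi/4$ and $p=1+\tan^2\varphi\in(1,2]$.
Since $f$ has mean $1$, we have $\|f\|_p\le e^{r(1-1/p)/8}=e^{r\sin^2\varphi/8}$, and likewise for $f'$.
As $e^{i\varphi\ip xy}=\cos^r\varphi\prod_j(1+i\tan\varphi\,x_jy_j)$, H\"older's inequality and Theorem~\ref{thm:beckner} yield
\[
|\psi(\varphi\sqrt r)|\le\cos^r\varphi\,\|f\|_p\|T_{i\tan\varphi}f'\|_{p'}
\le\cos^r\varphi\,\|f\|_p\|f'\|_p\le e^{-r\sin^2\varphi/4}.
\]
Since $\sin\varphi\ge0.9\varphi$ in this range and $|\psi|$ is even,
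\begin{equation}
\label{eq:decay}
|\psi(\tau)|\le e^{-\tau^2/5}\qquad(|\tau|\le\pi\sqrt r/4).
\end{equation}

Because $\ip xy-s\in4\mathbb Z$, Fourier inversion shows that the probability of $\ip xy=s$ under the conditioned measures equals
\[
\frac2{\pi\sqrt r}\int_{-\pi\sqrt r/4}^{\pi\sqrt r/4}\psi(\tau)e^{-i\tau w}\,d\tau.
\]
By \eqref{eq:clt2} and \eqref{eq:decay}, the difference between this integral and $\sqrt{2\pi}\,e^{-w^2/2}$ tends to $0$ as $\delta\to0$ and $r\to\infty$, uniformly in the pair and in $w$.
So the integral is at least $e^{-15^2/2}$ for suitable $\delta$ and $r\ge r_0$.
Removing the conditioning costs a factor of at most $4$.
\end{proof}

Fix these constants, decreasing $\delta$ if necessary so that $\gamma\le1/600$.
When $|w|$ is large, we move the inner product of the centers towards $s$ by pairing pillars over a random base.
Progress is measured by
\[
\Phi(\nu,\nu')=g(\nu)+g(\nu')+4\Delta,\qquad\text{where }\Delta=|s-\ip h{h'}|=|w|\sqrt r.
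\]

\begin{lem}
\label{lem:move}
Let $(\nu,\nu')$ be a stable pair with $\Phi=\Phi(\nu,\nu')\le\delta r/101$ and $|w|\ge15$.
There is a random stable pair $(\nu_*,\nu'_*)$, taking finitely many values, such that
\begin{enumerate}[$(1)$]
\item $\E\,\Phi(\nu_*,\nu'_*)\le\Phi-\Delta$;
\item if $\E\,P(\nu_*,\nu'_*)\ge e^{-b^2}$ with $b\ge0$, then $P(\nu,\nu')\ge e^{-(b+2|w|)^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:gD} we have $D(\nu),D(\nu')\le\delta r$.
Put $\rho=w/\sqrt r$, so that $|\rho|=\Delta/r\le\delta$.
Form a base $T$ by taking each coordinate vector independently with probability $|\rho|$, and choose one of the $2^{|T|}$ pillars $\Pi$ over $T$ uniformly.
Given these choices, take $\bar x\in\Pi$ and $\bar y\in\operatorname{sgn}(\rho)\Pi$ uniformly and independently.
Then $\bar x$ and $\bar y$ are each uniform on $Q$, and their joint density is
\[
L(\bar x,\bar y)=\prod_{j=1}^r(1+\rho\bar x_j\bar y_j).
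\]
Generate $x$ from $\bar x$ and $y$ from $\bar y$ by the couplings in \eqref{eq:split}, using independent randomness.
Let $\pi$ be the resulting law of $(x,y)$.

Given $(T,\Pi)$, the points $x$ and $y$ are independent, with laws $\nu_\Pi$ and $\nu'_\Pi$, say.
We have $\E\nu_\Pi=\nu$ and $\nu_\Pi\le2^{|T|}\nu$.
By \eqref{eq:mix},
\[
\E g(\nu_\Pi)\le g(\nu)+\E|T|\log2\le g(\nu)+\Delta,
\]
and similarly for $\nu'$.
Decompose $\nu_\Pi$ and $\nu'_\Pi$ by Lemma~\ref{lem:decomp}, and choose pieces $\nu_*$ and $\nu'_*$ independently according to their weights.
They are supported on $\Omega$, and
\begin{equation}
\label{eq:pieces}
\pi=\E(\nu_*\times\nu'_*),\qquad \E\bigl(g(\nu_*)+g(\nu'_*)\bigr)\le g(\nu)+g(\nu')+2\Delta.
\end{equation}

We now estimate the first two moments of $Z$ under $\pi$.
If $U,V\colon Q\to\R^r$ have mean zero, then expansion in the characters of $Q$ gives
\[
|\E\ip{U(\bar x)}{V(\bar y)}|=\Bigl|\sum_{I\ne\emptyset}\rho^{|I|}\ip{\widehat U(I)}{\widehat V(I)}\Bigr|\le|\rho|\,\|U\|_2\|V\|_2.
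\]
Expand $\E\ip xy$ by \eqref{eq:split}, replacing $u$ by $\E(u\mid\bar x)$ and $v$ by $\E(v\mid\bar y)$.
Since $\E\ip{\bar x}{\bar y}=\rho r$, we find
\begin{equation}
\label{eq:first}
|\E_\pi Z-w|\le(2\gamma+\gamma^2)|w|\le|w|/200.
\end{equation}

For the second moment, write $\sqrt r\,Z=\ip x{y-h'}+\ip{x-h}{h'}$ and apply \eqref{eq:subg}, first to $y$ and then to $x$.
As $|x|^2=r$ and $|h'|^2\le2\delta r$, we obtain
\[
\E_{\nu\times\nu'}e^{\xi Z}\le e^{\sigma^2\xi^2/2}\quad(\xi\in\R),\qquad\text{where }\sigma^2=\lambda(1+2\delta).
\]
Averaging over a centered Gaussian $\xi$ of variance $0.99/\sigma^2$ gives $\E_{\nu\times\nu'}\exp(0.99Z^2/(2\sigma^2))\le10$.
The measures $\pi$ and $\nu\times\nu'$ arise by the same random map from the densities $L$ and $1$ on $Q\times Q$.
Hence
\[
D(\pi\|\nu\times\nu')\le r\sum_{j\ge1}\frac{\rho^{2j}}{2j(2j-1)}\le\frac{(1+\rho^2)w^2}2.
\]
Now \eqref{eq:gibbs} shows that
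\[
\E_\pi Z^2\le\frac{\sigma^2}{0.99}\bigl((1+\rho^2)w^2+2\log10\bigr)\le1.03w^2+5.
\]
Together with \eqref{eq:first} and $|w|\ge15$, this gives
\[
\E_\pi(Z-w)^2\le0.04w^2+5\le w^2/16.
\]
The mean of $\ip xy$ under $\nu_*\times\nu'_*$ is $\ip{h(\nu_*)}{h(\nu'_*)}$.
By Jensen's inequality,
\[
\E\bigl|s-\ip{h(\nu_*)}{h(\nu'_*)}\bigr|\le\sqrt r\,\E_\pi|Z-w|\le\Delta/4.
\]
This and \eqref{eq:pieces} prove~(1).

For~(2), write $P(\nu,\nu')=e^{-a^2}$ with $a\ge0$.
Here $a$ is finite, because $\pi$ is absolutely continuous with respect to $\nu\times\nu'$.
For $\ell>1$ we have $\|L\|_\ell^\ell\le\cosh^r(\ell\rho)\le e^{\ell^2w^2/2}$.
By H\"older's inequality,
\[
e^{-b^2}\le\pi\{\ip xy=s\}\le e^{\ell w^2/2}e^{-a^2(1-1/\ell)}.
\]
If $a\le2|w|$, there is nothing to prove.
Otherwise take $\ell=a/|w|$ to get $b^2\ge a^2-\frac32a|w|\ge(a-2|w|)^2$.
\end{proof}

\begin{prop}
\label{prop:stable}
If $r\ge r_0$, every stable pair with $\Phi=\Phi(\nu,\nu')\le\delta r/101$ satisfies
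\[
P(\nu,\nu')\ge\frac{c_0^2}r\exp(-72\Phi^2/r).
\]
\end{prop}

\begin{proof}
Put $F(\Phi)=6\Phi/\sqrt r+\sqrt{\log(\sqrt r/c_0)}$.
It is enough to prove $P(\nu,\nu')\ge e^{-F(\Phi)^2}$, which we do by induction on $\lfloor\Phi\rfloor$.
If $|w|\le15$, which includes the case $\Phi<1$, this follows from Lemma~\ref{lem:local}.

Otherwise apply Lemma~\ref{lem:move}.
Since $\Phi(\nu_*,\nu'_*)\ge0$, Markov's inequality shows that $\Phi(\nu_*,\nu'_*)\le\Phi-\Delta/2$ with probability at least $\Delta/(2\Phi)$.
As $\Delta/2>1$, the induction hypothesis applies to these pairs.
Put
\[
F_1=F(\Phi-\Delta/2)=F(\Phi)-3|w|.
\]
We have $F_1\ge5\Phi/\sqrt r$, because $\Phi\ge4\Delta$.
Thus $\E\,P(\nu_*,\nu'_*)\ge e^{-b^2}$, where
\[
b=\sqrt{F_1^2+\log(2\Phi/\Delta)}\le F_1+\frac{\Phi}{\Delta F_1}\le F_1+1.
\]
Therefore $b+2|w|\le F(\Phi)$, and Lemma~\ref{lem:move}(2) completes the induction.
\end{proof}

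\begin{proof}[Proof of Theorem~\ref{thm:two}]
The uniform measures on $A$ and $B$ satisfy $g\le D\le t+\log2\le2t$.
Decompose both by Lemma~\ref{lem:decomp}, and choose pieces $\nu,\nu'$ independently according to their weights.
Then $p_s(A,B)=\E\,P(\nu,\nu')$.
With probability at least $1/2$ we have $g(\nu)+g(\nu')\le8t$.
For these pairs, \eqref{eq:center} and \eqref{eq:gD} give
\[
|\ip h{h'}|\le D(\nu)+D(\nu')\le808t,\qquad \Phi(\nu,\nu')\le3240t+4|s|.
\]
In case~(1) it follows that $|w|\le2+808/64<15$, and $808t\le\delta r$ once $r_1$ is large.
So Lemma~\ref{lem:local} applies.
In case~(2) we have $\Phi\le\delta r/101$ once $c_1$ is small, and Proposition~\ref{prop:stable} applies.
\end{proof}

\noindent{\bf Remark.}
The order of the exponent in part~(2) cannot be improved.
Let $s\le0$, let $t$ be an integer, and let $A=B$ consist of the points of $\Omega$ whose first $t$ entries are $1$.
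Hoeffding's inequality then gives $p_s(A,B)\le2\exp(-(t+|s|)^2/(2r))$.

\section{The gap of the theta function}
\label{sec:gap}

For a set $S$ of integers smaller than $r$, let $\Gamma_S$ be the graph on $\Omega$ in which $x$ and $y$ are adjacent when $\ip xy\in S$.
We say that $\Gamma_S$ is \emph{$(t,p)$-dense}, where $p>0$, if at least a proportion $p$ of the pairs in $A\times B$ are adjacent whenever $\mu(A),\mu(B)\ge e^{-t}$.

\subsection{Free pillars}

A pillar over a base is \emph{free} if none of its inner products with the base belongs to $S$.
A sequence in $\Omega$, possibly with repetitions, is \emph{independent} if no two of its terms are adjacent.
Equivalently, each term lies in a free pillar over the base formed by the earlier terms.
The next lemma is the counting argument of~\cite{KW,AR} in this language.

\begin{lem}
\label{lem:pillar}
Let $\Gamma_S$ be $(t,p)$-dense, and let $q\ge\max\{2,t/p\}$ be an integer.
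\begin{enumerate}[$(1)$]
\item A uniformly random sequence in $\Omega^{2q}$ is independent with probability at most $\binom{2q}qe^{-tq}$.
\item For every $N\le e^{t/2}$ there are $x_1,\dots,x_N\in\Omega$ such that the graph on $\{1,\dots,N\}$ in which $i$ and $j$ are adjacent when $\ip{x_i}{x_j}\in S$ has independence number less than $2q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x_1,\dots,x_{2q}$ be the random sequence.
Let $U_j$ be the set of points of $\Omega$ in the free pillars over $(x_1,\dots,x_{j-1})$, so that $\Omega=U_1\supset U_2\supset\cdots$.
If $\mu(U_j)<e^{-t}$, put $E_j=U_j$.
Otherwise let $E_j$ be the set of points of $\Omega$ that have fewer than $p|U_j|$ neighbors in $U_j$.
In both cases $\mu(E_j)<e^{-t}$; in the second case this is because $\Gamma_S$ is $(t,p)$-dense.
The set $E_j$ depends only on $x_1,\dots,x_{j-1}$.

Suppose that the sequence is independent, so that $x_j\in U_j$ for all $j$.
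If $x_j\notin E_j$, then $\mu(U_j)\ge e^{-t}$ and $\mu(U_{j+1})\le(1-p)\mu(U_j)$.
Since $(1-p)^q<e^{-t}$, this happens for at most $q$ indices.
Hence $x_j\in E_j$ for at least $q$ indices.
For any prescribed set of $q$ indices, this event has probability at most $e^{-tq}$.
This proves~(1).

For~(2), choose the $N$ points uniformly and independently.
The expected number of independent sets of size $2q$ is at most
\[
\binom N{2q}\binom{2q}qe^{-tq}\le\frac1{(q!)^2}<1.\qedhere
\]
\end{proof}

\subsection{A logarithmic number of colors}
\label{sec:log}

Let $t$ be an integer with $t\ge r_1$, and put $m=64t$ and $r=m^2$.
By Theorem~\ref{thm:two}(1),
\begin{equation}
\label{eq:dense}
\Gamma_S\text{ is }\bigl(t,\,c_1|S|/m\bigr)\text{-dense for every nonempty }S\subset4\mathbb Z\cap[-2m,2m].
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $t=\lceil\max\{r_1,2\log N\}\rceil$ and $S=\{-m\}$.
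By \eqref{eq:dense} and Lemma~\ref{lem:pillar}(2), there is a graph $G$ on $N$ vertices with $\alpha(G)=O(tm)=O(\log^2N)$.
The unit vectors $x_i/m$ have inner product $-1/m$ on every edge, so they form a strict vector $(m+1)$-coloring.
Thus $\vartheta(\overline G)\le m+1=O(\log N)$, and $\vartheta(G)\ge N/(m+1)$ by Proposition~\ref{prop:gram}.
The last assertion follows, since $\chi(G)\ge N/\alpha(G)$.
\end{proof}

When an interval of inner products is allowed, the same argument is sharp.

\begin{thm}
\label{thm:vector}
The maximum of $\chi(G)/\chi_v(G)$ over all graphs on $N$ vertices is $\Theta(N/\log^2N)$.
\end{thm}

\begin{proof}
Keep the same $t$, and take $S=4\mathbb Z\cap[-2m,-m]$.
By \eqref{eq:dense}, $\Gamma_S$ is $(t,c_1/4)$-dense.
Lemma~\ref{lem:pillar}(2) gives a graph with $\alpha(G)=O(\log N)$, and the vectors $x_i/m$ show that $\chi_v(G)\le m+1=O(\log N)$.
This proves the lower bound.
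The upper bound follows from \eqref{eq:erdos}.
\end{proof}

\subsection{Fewer colors}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
Let $m_0=\max\{r_1,2/c_1\}$.
If $\kappa<m_0+2$, the graph with no edges has the required properties, provided that $C\ge m_0+2$.
Otherwise put
\[
m=\lfloor\kappa\rfloor-1,\qquad t=\lceil2\log N\rceil,\qquad r=4tm,\qquad s=-4t.
\]
Then $m\ge m_0$, so $r\ge r_1$ and $t+|s|=5t\le c_1r$.
By Theorem~\ref{thm:two}(2), the graph $\Gamma_{\{s\}}$ is $(t,p)$-dense with
\[
p=\frac{c_1}{4tm}\exp\Bigl(-\frac{25C_1t}{4m}\Bigr).
\]
Since $\kappa/3\le m\le\log N$, Lemma~\ref{lem:pillar}(2) gives a graph $G$ on $N$ vertices with
\[
\alpha(G)=O(t/p)\le N^{O(1/\kappa)}\cdot O(\log^3N).
\]
The last factor can be absorbed into the first, because $N^{1/\kappa}\ge\log N>e$.
The unit vectors $x_i/\sqrt r$ have inner product $s/r=-1/m$ on every edge.
Hence $\vartheta(\overline G)\le m+1\le\kappa$, and Proposition~\ref{prop:gram} gives $\vartheta(G)\ge N/\kappa$.
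\end{proof}

\section{Nearly orthogonal sets}
\label{sec:orth}

We now let the prescribed inner product be $0$.
Random tensor products were applied to $M(d,k)$ by Alon and Szegedy~\cite{AS}, following Feige~\cite{Fei}.
Haviv, Mattheus, Milojevi\'c and Wigderson~\cite{HMMW} combined them with the counting argument of~\cite{AR} over finite fields.
Theorem~\ref{thm:two} makes this combination available over the reals.

\begin{thm}
\label{thm:orth}
For all integers $d\ge k\ge2$ we have $M(d,k)\ge d^{c\sqrt k/\log k}$.
\end{thm}

\begin{proof}
Since $M(d,k)\ge d$, we may assume that $k$ is large, by decreasing $c$.
Use the parameters of Section~\ref{sec:log} with $S=\{0\}$ and $q=\lceil tm/c_1\rceil$.
Both $r$ and $q$ are $O(t^2)$.
So we can choose $t$ of order $\sqrt k$ such that $r\le k$ and $2q\le k$.
Put
\[
n=\Bigl\lfloor\frac{\log d}{\log r}\Bigr\rfloor\ge\frac{\log d}{2\log k},\qquad N=\bigl\lfloor(e^{t/2}/2)^n\bigr\rfloor.
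\]
Choose points $x_{ij}\in\Omega$ uniformly and independently, and form the vectors
\[
v_i=x_{i1}\otimes\cdots\otimes x_{in}\in\R^{r^n}\subset\R^d\qquad(1\le i\le N).
\]
The vectors $v_i$ with $i\in I$ are pairwise non-orthogonal exactly when each of the $n$ sequences $(x_{ij})_{i\in I}$ is independent in $\Gamma_{\{0\}}$.
For $|I|=2q$, Lemma~\ref{lem:pillar}(1) bounds the probability of this event by $(4e^{-t})^{qn}\le N^{-2q}$.
As $\binom N{2q}N^{-2q}<1$, there is an outcome in which any $2q$ of the vectors include an orthogonal pair.
Replacing $v_i$ by $i\,v_i$ makes them distinct.
Finally, for large $k$ we have $N\ge e^{tn/4}\ge d^{t/(8\log k)}$.
\end{proof}

\begin{cor}
For every $k\ge2$ and all sufficiently large $N$, there is a graph $G$ on $N$ vertices with $\alpha(G)\le k$ and $\vartheta(G)\ge\frac12N^{1-C\log k/\sqrt k}$.
\end{cor}

\begin{proof}
Let $c$ be the constant of Theorem~\ref{thm:orth}, and put $d=\lceil N^{\log k/(c\sqrt k)}\rceil$.
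For large $N$ we have $d\ge k$.
Take $N$ of the vectors supplied by that theorem, normalize them, and let $G$ be their orthogonality graph.
Then $\alpha(G)\le k$.
The matrix $B_{ij}=\ip{v_i}{v_j}^2/N$ is positive semidefinite, has trace $1$ and vanishes on the edges.
The sum of its entries is
\[
\frac1N\operatorname{tr}\Bigl[\Bigl(\sum_iv_iv_i^{\mathsf T}\Bigr)^2\Bigr]\ge\frac Nd.\qedhere
\]
\end{proof}

\section{Closing remarks}
\label{sec:closing}

Theorem~\ref{thm:main} answers Problem~\ref{prob:main}, but it does not determine the power of the logarithm.
The maximum of $\vartheta(G)/\alpha(G)$ lies between $cN/\log^3N$ and $CN/\log^2N$.
Our proof loses one logarithm in comparison with Theorem~\ref{thm:vector}, because a single inner product is taken by only a proportion of order $1/\log N$ of all pairs.
A positive answer to the following question would close the gap.

\begin{prob}
Are there graphs on $N$ vertices for which both $\alpha(G)$ and $\vartheta(\overline G)$ are $O(\log N)$?
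\end{prob}

The square root in Theorem~\ref{thm:orth} has the same source.
A base has to shrink the free pillars by a factor $e^{-t}$, and each new base vector is only guaranteed to remove a proportion of order $1/t$.
This leads to bases of size about $t^2$.
Over finite fields a constant proportion of all pairs is orthogonal, and the exponent obtained in~\cite{HMMW} is of order $k/\log k$.
We do not know whether this difference is real.

\begin{prob}
Is $\limsup_{d\to\infty}\log M(d,k)/\log d$ equal to $k^{1-o(1)}$ as $k\to\infty$?
\end{prob}

\end{document}
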